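\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Hom}{Hom}
\def\ve{\varepsilon}
\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\F{\mathbb F}
\parskip=\medskipamount

\begin{document}

\title{On algebraic lattices with bounded periodic orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
McMullen conjectured that an irreducible matrix $U\in GL_N(\Z)$ of infinite order has periodic points of arbitrarily large period in some compact invariant set of lattices. We prove this in every dimension when the field $\Q[U]$ is Galois, and more generally when it is cyclic or dihedral over a proper subfield. Over $\F_q[T]$ we prove the conjecture for all $N$, with no condition on the field.
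\end{abstract}
\maketitle

\section{Introduction}

Every real quadratic field contains infinitely many periodic continued fractions with uniformly bounded partial quotients. Our results concern McMullen's conjectured extension of this fact to fields of arbitrary degree.

\begin{theorem}\label{T1}
Let $U\in GL_N(\Z)$ have infinite order and irreducible characteristic polynomial. Assume that the field $K=\Q[U]$ is Galois over $\Q$, or more generally that it is cyclic or dihedral over some subfield $F\neq K$. Then some compact $U$-invariant subset of $PGL_N(\R)/GL_N(\Z)$ contains $U$-periodic points of arbitrarily large period.
\end{theorem}

Here period means least period. An extension $K/F$ of degree $d\geq3$ is called dihedral if the Galois group of its normal closure acts on the $d$ embeddings as the symmetry group of a regular $d$-gon acts on its vertices. The hypothesis holds whenever $K$ has a non-trivial automorphism.

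In positive characteristic no such hypothesis is needed.

\begin{theorem}\label{T2}
Let $U\in GL_N(\F_q[T])$ have infinite order and irreducible characteristic polynomial. Then some compact $U$-invariant subset of
$$
PGL_N\big(\F_q((1/T))\big)/GL_N(\F_q[T])
$$
contains $U$-periodic points of arbitrarily large period.
\end{theorem}

\begin{remark}
For $N=2$, Theorem \ref{T1} is the statement on continued fractions above, due to Wilson \cite{W}. McMullen \cite{Mc} conjectured its conclusion for every irreducible $U$ of infinite order. By treating relative quadratic extensions, he proved it when $U$ is conjugate to $U^{-1}$ over $\Q$. This does not cover, for instance, any unit of a cyclic field of prime degree $N\geq 5$.

The later work known to us concerns $N=2$ and the dependence of the bound on the field. Mercat \cite{Me} showed that Zaremba's conjecture gives an absolute bound. Bourgain \cite{B} used Mercat's construction to get an absolute bound for most discriminants with a small solution of the Pell equation. A proof of Zaremba's conjecture has since been announced in \cite{S}, \cite{Z}. Quadratic function fields are studied in \cite{Ma}. We use none of these results.
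\end{remark}

We treat the two theorems together. Let $(R,k,k_\infty)$ be either $(\Z,\Q,\R)$ or $\big(\F_q[T],\F_q(T),\F_q((1/T))\big)$. Note that $N\geq2$, since $R^*$ is finite. Identify $k^N$ with $K=k[U]$, so that $U$ becomes multiplication by an element $\ve$. Elements of $K$ are always identified with the corresponding multiplication maps.

By a lattice in $K$ we mean the $R$-span of a $k$-basis. Every such lattice $L$ is periodic. Indeed $aR^N\subset L\subset a^{-1}R^N$ for some $a\neq0$ in $R$, and $\ve$ permutes the finitely many lattices with this property. If $\ve^jL=cL$ with $c\in k_\infty^*$, then $c\in k$ and $c^N\in R^*$, so that $cL=L$. Thus $L$ and its homothety class have the same period. We may also replace $\ve$ by a power $\ve^m$, at the cost of taking the union of $m$ translates of the compact set.

\begin{remark}
We may assume that
\begin{equation}\label{1.1}
k(\ve^m)=K\qquad\text{for all } m\geq1.
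\end{equation}
Suppose instead that $\eta=\ve^m$ generates a proper subfield $K'$. Write $K=V_1\oplus V_2$ with non-zero $K'$-subspaces $V_i$, and choose lattices $L_i\subset V_i$ with $\eta L_i=L_i$. For a linear map $\phi:V_2\otimes k_\infty\to V_1\otimes k_\infty$ put
$$
L_\phi=\{x+\phi y+y;\ x\in L_1,\ y\in L_2\}.
$$
Then $L_\phi=L_{\phi'}$ exactly when $\phi-\phi'\in\Hom(L_2,L_1)$, and $\eta L_\phi=L_{\eta\phi\eta^{-1}}$. So the $L_\phi$ form a compact $\eta$-invariant set. No positive power of $\eta$ lies in $k$, because $U$ has infinite order. Given $j$, we can therefore find a $k$-linear $\phi:V_2\to V_1$ with $\eta^{j!}\phi\eta^{-j!}-\phi\neq0$. Rescale $\phi$ by an element of $k$ so that this difference is not in $\Hom(L_2,L_1)$. Then $L_\phi$ is a lattice in $K$ of period greater than $j$.
\end{remark}

Assume \eqref{1.1} from now on. In characteristic $p$, the case $m=p$ shows that $K/k$ is separable.

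As in \cite{W} and \cite{Mc}, our orbits will follow a few fixed periodic orbits for a long time, with bounded jumps in between. The difficulty is to choose the jumps so that the field does not change. This is the content of the next statement, whose proof occupies \S2.

\begin{proposition}\label{P}
Let $K/k$ be separable of degree $N\geq2$. If $k=\Q$, assume that $K$ is cyclic or dihedral over a proper subfield. Then there are $r\geq 2$ and invertible $k$-linear maps $A_1,\dots,A_r$ of $K$, with $A_1\notin K$, such that
\begin{equation}\label{1.2}
\det\big(x-\lambda A_r\,\lambda A_{r-1}\cdots\lambda A_1\big)=\det(x-\lambda^r)\qquad\text{for all }\lambda\in K.
\end{equation}
One may take $r=2$ if $k=\Q$, and $r=p$ in characteristic $p$.
\end{proposition}

We now deduce the theorems. By \eqref{1.2} with $\lambda=1$, the map $A_r\cdots A_1$ is unipotent. It therefore preserves some lattice $\Lambda_0$ in $K$ (add up the images of any lattice under its powers of exponent $0,\dots,N-1$). Put $\Lambda_s=A_s\Lambda_{s-1}$, so that $\Lambda_r=\Lambda_0$. After replacing $\ve$ by a power, we have
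\begin{equation}\label{1.3}
\ve\Lambda_s=\Lambda_s\qquad(0\leq s\leq r).
\end{equation}

Let $x\mapsto x_1,\dots,x_N$ be the $k$-embeddings of $K$ into a sufficiently large finite extension of $k_\infty$, ordered so that $|\ve_1|\geq\dots\geq|\ve_N|$. We use them as coordinates, with the sup norm. Elements of $K$ are then diagonal matrices.

For a suitable $c>0$, there are infinitely many $n\geq1$ such that
\begin{equation}\label{1.4}
|\ve_i^{rn}-\ve_j^{rn}|\geq c\max(|\ve_i|,|\ve_j|)^{rn}\qquad(i\neq j).
\end{equation}
For the pairs with $|\ve_i|\neq|\ve_j|$ this holds for every $n$. For the other pairs, the ratios $\rho=(\ve_i/\ve_j)^r$ lie in a compact group and differ from $1$ by \eqref{1.1}. It suffices to take those $n$ for which all the $\rho^{n-1}$ are close to $1$.

Fix such an $n$. The implied constants below do not depend on it. Write
$$
\lambda=\ve^n,\qquad \mu=\lambda^r,\qquad Q_s=\lambda A_s,
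$$
$$
M_0=Q_r\cdots Q_1,\qquad M_s=Q_sM_{s-1}Q_s^{-1}\qquad(1\leq s\leq r).
$$
The $M_s$ are the cyclic rearrangements of the product $M_0$, and $M_r=M_0$. By \eqref{1.2}, each has the distinct eigenvalues $\mu_1,\dots,\mu_N$. For the exterior powers we have
\begin{equation}\label{1.5}
\|\wedge^mQ_s\|\lesssim|\lambda_1\cdots\lambda_m|,\qquad\text{hence}\qquad\|\wedge^mM_s\|\lesssim|\mu_1\cdots\mu_m|.
\end{equation}

Each entry of $\adj(\mu_i-M_s)$ is a sum of $O(1)$ terms of the form $\pm\mu_i^{N-1-m}$ times an $m\times m$ minor of $M_s$. Since
$$
|\mu_i|^{N-m}|\mu_1\cdots\mu_m|\leq\prod_{j=1}^N\max(|\mu_i|,|\mu_j|),
$$
it follows from \eqref{1.4} and \eqref{1.5} that the spectral projections of $M_s$ satisfy
\begin{equation}\label{1.6}
P_{s,i}=\frac{\adj(\mu_i-M_s)}{\prod_{j\neq i}(\mu_i-\mu_j)},\qquad \|P_{s,i}\|\lesssim1.
\end{equation}

Take $N^2$ vectors of $K$, not depending on $n$, any $N$ of which form a basis. As $\|P_{s,i}\|\geq1$, all but at most $N-1$ of them satisfy $\|P_{s,i}v\|\gtrsim1$. Hence for each $s$ one of them, say $v$, satisfies this for all $i$. Define a $k$-linear map $g_s$ of $K=k[\mu]$ by $g_s(f(\mu))=f(M_s)v$ for polynomials $f$ over $k$. This is well defined by \eqref{1.2} and the Cayley--Hamilton theorem. In coordinates, $g_sx=\sum_ix_iP_{s,i}v$, and so $P_{s,i}g_sx=x_iP_{s,i}v$. With \eqref{1.6} this gives
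\begin{equation}\label{1.7}
\|g_s\|,\ \|g_s^{-1}\|\lesssim1,\qquad M_sg_s=g_s\mu.
\end{equation}
We take $g_r=g_0$.

The map $\kappa_s=g_s^{-1}Q_sg_{s-1}$ commutes with $\mu$, so it belongs to $K$. Moreover $\kappa_1\cdots\kappa_r=\lambda^r$. Put $\beta_s=\kappa_s/\lambda$, with coordinates $\beta_{s,i}$. By \eqref{1.5} and \eqref{1.7},
$$
|\beta_{s,1}\cdots\beta_{s,m}|\lesssim1\qquad(1\leq s\leq r,\ 1\leq m\leq N).
$$
For fixed $m$ the product of these $r$ numbers equals $1$, so each is also $\gtrsim1$. Dividing the bounds for consecutive $m$, we obtain
\begin{equation}\label{1.8}
\|\beta_s\|,\ \|\beta_s^{-1}\|\lesssim1.
\end{equation}

Next consider
$$
H_{s,j}=\ve^jA_sg_{s-1}\ve^{-j}\qquad(1\leq s\leq r,\ 0\leq j\leq n).
$$
The absolute value of each entry is a monotone function of $j$. Both $H_{s,0}=A_sg_{s-1}$ and $H_{s,n}=g_s\beta_s$ are bounded, and $\det H_{s,j}$ does not depend on $j$. Therefore
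\begin{equation}\label{1.9}
\|H_{s,j}\|,\ \|H_{s,j}^{-1}\|\lesssim1.
\end{equation}

Our lattices are $L_s=g_s^{-1}\Lambda_s$. From \eqref{1.3},
\begin{equation}\label{1.10}
\kappa_sL_{s-1}=L_s,\qquad H_{s,j}\,\ve^jL_{s-1}=\Lambda_s.
\end{equation}
Thus $\ve^{rn}L_0=L_0$, and
$$
\ve^{(s-1)n+j}L_0=(\beta_1\cdots\beta_{s-1})^{-1}H_{s,j}^{-1}\Lambda_s\qquad(1\leq s\leq r,\ 0\leq j\leq n).
$$
By \eqref{1.8} and \eqref{1.9}, the whole orbit of $L_0$ lies in a compact set independent of $n$. The closure of the union of these orbits, over all $n$ satisfying \eqref{1.4}, is compact and invariant.

Finally we bound from below the period $\ell$ of $L_0$, which by \eqref{1.10} is the period of every $L_s$. If $\ell\mid j$, then $H_{s,j}g_{s-1}^{-1}$ is bounded and maps $\Lambda_{s-1}$ onto $\Lambda_s$. There are at most $C$ such maps, with $C$ an integer independent of $n$. Suppose that $n\geq C\ell$. Then for each $s$ we have $H_{s,j}=H_{s,j'}$ for some $j<j'$. So $A_sg_{s-1}$ commutes with $\ve^{j'-j}$, and lies in $K$ by \eqref{1.1}. Taking $s=r$ gives
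$$
g_0=g_r=\lambda\,A_rg_{r-1}\,\kappa_r^{-1}\in K.
$$
Taking $s=1$ then gives $A_1\in K$, which is false. Hence
\begin{equation}\label{1.11}
n/C<\ell\leq rn,
\end{equation}
and Theorems \ref{T1} and \ref{T2} follow.

\begin{remark}
For $k=\Q$, the orbits just constructed lie in a compact set of lattices of $K\otimes\R$ that can be chosen to depend on $K$ alone, for all units $\ve$ satisfying \eqref{1.1} at once. Indeed, the powers of each $\rho$ equidistribute on the circle, so \eqref{1.4} holds for infinitely many $n$ with $c=c(N)$. Let $|\ve|^t$ be the diagonal map with entries $|\ve_i|^t$. The proof of \eqref{1.9} applies with $|\ve|^t$ in place of $\ve^j$, for real $t\in[0,n]$, and the lattices $|\ve|^t\Lambda_s$ stay in a fixed compact set by Dirichlet's unit theorem. So the entire flow line of $L_0$ is bounded, uniformly in $\ve$.

By contrast, for totally real fields of degree $N\geq3$, the conjecture of Cassels and Swinnerton-Dyer \cite{CS} implies that a compact set contains only finitely many compact orbits of the full diagonal group.
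\end{remark}

\begin{remark}
Theorem \ref{T1} does not settle McMullen's conjecture over $\Z$ in full. We do not know an identity \eqref{1.2} for a field with Galois group $S_N$, $N\geq4$. The hypothesis on $K$ enters only through Proposition \ref{P}.
\end{remark}

\section{Proof of the Proposition}

First let $k=\Q$, and let $K/F$ be cyclic or dihedral of degree $d\geq2$. The characteristic polynomial over $\Q$ of an $F$-linear map is the norm of its characteristic polynomial over $F$. It is therefore enough to find $F$-linear maps $A_1,A_2$ that satisfy \eqref{1.2} over $F$.

If $d$ is even, then $K$ is quadratic over an intermediate field; in the dihedral case, the pairs of opposite vertices form a system of blocks. So we may assume that $d=2$ or that $d$ is odd.

Let $E$ be the normal closure of $K/F$. Identify $K\otimes_FE$ with $E^d$ by means of the embeddings, so that elements of $K$ are diagonal matrices. The group $G=\mathrm{Gal}(E/F)$ acts on $d\times d$ matrices over $E$ by ring automorphisms, through
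\begin{equation}\label{2.1}
(\gamma*a)_{\gamma i,\gamma j}=\gamma(a_{ij}).
\end{equation}
The $F$-linear maps of $K$ are exactly the matrices fixed by this action.

The case $d=2$ is a form of the construction in \cite{W}, \cite{Mc}. Write $K=F(\delta)$ with $\delta^2\in F$, and take
$$
A_1=\begin{pmatrix}1&1+\delta\\1-\delta&1\end{pmatrix},\qquad
A_2=\begin{pmatrix}1&1+\delta^{-1}\\1-\delta^{-1}&1\end{pmatrix}.
$$
Both are fixed by $G$, and $A_1$ is not diagonal. Their determinants are $\delta^2$ and $\delta^{-2}$. The trace of $\lambda A_2\lambda A_1$ is
$$
\lambda_1^2+\lambda_2^2+\lambda_1\lambda_2\big[(1+\delta^{-1})(1-\delta)+(1-\delta^{-1})(1+\delta)\big]=\lambda_1^2+\lambda_2^2.
$$
This proves \eqref{1.2}.

For odd $d$ we use the Cayley transform of a cyclic shift.

\begin{lemma}\label{L1}
Let $d\geq3$ be odd and let $S$ be the permutation matrix of a $d$-cycle. Let $\theta\in E^*$ satisfy $\theta^{2d}\neq1$, and put
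$$
\sigma=\theta S,\qquad W=(1+\sigma)(1-\sigma)^{-1}.
$$
Then $W$ is invertible and not diagonal. For every diagonal matrix $\lambda$, the matrices $\lambda W\lambda W^{-1}$ and $\lambda^2$ have the same characteristic polynomial.
\end{lemma}

\begin{proof}
Since $d$ is odd, $S^2$ is again a $d$-cycle, and $\det(1-\sigma^2)=1-\theta^{2d}\neq0$. So $W$ is defined and invertible. It is not diagonal because $\sigma=(W-1)(W+1)^{-1}$ is not.

Let $y$ be an indeterminate and consider the $2d\times2d$ matrix
$$
\mathcal M=\begin{pmatrix}\lambda W&-y\\-y&\lambda W^{-1}\end{pmatrix}
\begin{pmatrix}1-\sigma&0\\0&1+\sigma\end{pmatrix}
=\begin{pmatrix}\lambda(1+\sigma)&-y(1+\sigma)\\-y(1-\sigma)&\lambda(1-\sigma)\end{pmatrix}.
$$
From the factorization,
\begin{equation}\label{2.2}
\det\mathcal M=(1-\theta^{2d})\det(\lambda W\lambda W^{-1}-y^2).
\end{equation}
On the other hand, conjugation by the block matrix $\left(\begin{smallmatrix}1&1\\1&-1\end{smallmatrix}\right)$ turns $\mathcal M$ into
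$$
\begin{pmatrix}\lambda-y&(\lambda+y)\sigma\\(\lambda-y)\sigma&\lambda+y\end{pmatrix}.
$$
Taking the Schur complement of the upper left block gives
\begin{equation}\label{2.3}
\det\mathcal M=\det(\lambda^2-y^2)\det(1-\varphi^{-1}\sigma\varphi\sigma),\qquad\varphi=(\lambda+y)(\lambda-y)^{-1}.
\end{equation}
As $\varphi$ is diagonal, $\varphi^{-1}\sigma\varphi\sigma$ has its non-zero entries in the same positions as the $d$-cycle $S^2$. The product of these entries is $\theta^{2d}$, since the contributions of $\varphi$ and $\varphi^{-1}$ cancel. Hence the last determinant in \eqref{2.3} equals $1-\theta^{2d}$. Comparison with \eqref{2.2} proves the lemma.
\end{proof}

Index the embeddings by $\Z/d\Z$ so that $G$ acts by maps $i\mapsto\pm i+b$, and let $S$ be the shift by $1$. Under \eqref{2.1}, rotations fix $S$ and reflections send it to $S^{-1}$.

If $K/F$ is cyclic, take $\theta=2$. Then $W$ is fixed by $G$, and $A_2=W$, $A_1=W^{-1}$ have the required properties.

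If $K/F$ is dihedral, choose $\delta\in E^*$ that is fixed by the rotations and negated by the reflections. Take $\theta=(m+\delta)/(m-\delta)$, with $m\in\Z$ chosen so that $\theta^{2d}\neq1$. A reflection sends $\sigma$ to $\sigma^{-1}$, hence $W$ to $-W$. Thus $\delta W$ is fixed by $G$, and we take $A_2=\delta W$, $A_1=A_2^{-1}$. This completes the proof for $k=\Q$.

Now let $k=\F_q(T)$, of characteristic $p$. Let $J$ be the map $x\mapsto\mathrm{Tr}_{K/k}(x)$, viewed as a $k$-linear map of $K$ into itself. In the coordinates given by the $N$ embeddings, all entries of $J$ equal $1$. Put
\begin{equation}\label{2.4}
A_s=1-\frac{J}{T+s+N}\qquad(1\leq s\leq p).
\end{equation}
These matrices are not diagonal, and $\det A_s=(T+s)/(T+s+N)\neq0$. So the Proposition follows from the next lemma. The functionals in its proof are formal versions of the integrals of $\prod(t-\lambda_l)$ that Bandlow and Musiker \cite{BM} used to construct quasi-invariants of the symmetric group.

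\begin{lemma}\label{L2}
For every diagonal matrix $\lambda=\mathrm{diag}(\lambda_1,\dots,\lambda_N)$ over $\bar k$,
$$
\det(x-\lambda A_p\cdots\lambda A_1)=\prod_{i=1}^N(x-\lambda_i^p).
$$
\end{lemma}

\begin{proof}
This is a polynomial identity in the $\lambda_i$, so we may assume that they are distinct and non-zero. Then the $\lambda_i^p$ are distinct, and it suffices to show that each is an eigenvalue.

Fix $i$. For $s\in\Z$ define a linear functional $I_s$ on $\bar k[t]$ by
$$
I_s(t^m)=\frac{\lambda_i^m}{T+s+m}.
$$
Checking on monomials, we have for every polynomial $f$
\begin{equation}\label{2.5}
I_s(tf)=\lambda_iI_{s+1}(f),\qquad I_s\big((T+s)f+tf'\big)=f(\lambda_i),\qquad I_{s+p}=I_s.
\end{equation}
Let $P=\prod_l(t-\lambda_l)$ and $P_l=P/(t-\lambda_l)$, and let $w_s$ be the vector with coordinates $w_{s,l}=I_s(P_l)$. It is non-zero, because the $P_l$ span the polynomials of degree less than $N$ and $I_s(1)\neq0$. We have
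$$
tP_l=\lambda_lP_l+P,\qquad tP'=NP+\sum_l\lambda_lP_l.
$$
Applying \eqref{2.5} and using $P(\lambda_i)=0$, we get
$$
\lambda_iw_{s+1,l}=\lambda_lw_{s,l}+I_s(P),\qquad(T+s+N)I_s(P)+\sum_l\lambda_lw_{s,l}=0.
$$
By \eqref{2.4}, these two relations say that $\lambda_iw_{s+1}=A_s\lambda w_s$. Since $w_{p+1}=w_1$,
$$
(\lambda A_p\cdots\lambda A_1)\,\lambda w_1=\lambda_i^p\,\lambda w_1.\qedhere
$$
\end{proof}

This completes the proof of Proposition \ref{P}.

\end{document}
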